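\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\EO}{\mathrm{EO}}

\title{Deterministic Rescaling Algorithms for Submodular Function
Minimization and the Minimum-Norm Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic strongly polynomial algorithm that computes the
minimum-norm base of a submodular function on $n$ elements, and hence a
minimizer, in time $O(n^2\log n\cdot\EO+n^3\log n)$. For minimization, the best
previous algorithms, due to Ene and Nguyen, use the same number of evaluations
and either $n^3\log^{O(1)}n$ randomized or $n^{\omega+1}\log^{O(1)}n$
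deterministic time. For the minimum-norm base, we improve the strongly
polynomial bound by a factor of $n$. Our bound also holds for line search in a
submodular polyhedron, where the improvement is a factor of $n^2$.

There are two ingredients. The first is a deterministic cutting plane method
with $O(n\log(n/\varepsilon))$ oracle calls and $O(n^2)$ amortized operations
per call, which uses only rank-one rescalings. The second is a choice of query
points at which every greedy cut has an inverse polynomial margin, whatever the
function values are.

We also show that the minimum always has a dual certificate that can be checked
with $O(n\log n)$ evaluations, in place of the usual $O(n^2)$.
\end{abstract}

\section{Introduction}

A set function $f:2^V\to\R$ on a finite ground set $V$ is \emph{submodular} if
\[
f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y)\qquad\text{for all }X,Y\subseteq V.
\]
Let $n=|V|\ge2$ and $f(\emptyset)=0$, and let $\EO$ be the time needed for one
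evaluation of $f$. \emph{Submodular function minimization} is the problem
\begin{equation}\label{eq:sfm}
\min\{f(S):S\subseteq V\}.\tag{SFM}
\end{equation}
Gr\"otschel, Lov\'asz, and Schrijver \cite{GLS} solved it in strongly
polynomial time with the ellipsoid method, and combinatorial algorithms followed
\cite{IFF,Orlin,Schrijver}. Lee, Sidford, and Wong \cite{LSW} obtained the bound
$O(n^3\log^2n\cdot\EO+n^4\log^{O(1)}n)$. Dadush, V\'egh, and Zambelli
\cite{DVZ} recovered this bound through a black-box framework, which also gives
an $O((n^5\cdot\EO+n^6)\log^2n)$ algorithm based on geometric rescaling. Lattice
techniques led to $O(n^2\log n)$ evaluations in exponential time \cite{Jiang}
and to the bound $O(n^3\log n\cdot\EO+n^4\log n)$ \cite{JLSZ}.

The best current algorithms are those of Ene and Nguyen \cite{EN}. They make
$O(n^2\log n)$ evaluations and assume exact real arithmetic. The additional time
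is $n^3\log^{O(1)}n$ for a randomized algorithm that succeeds with high
probability, and $n^{\omega+1}\log^{O(1)}n$ for a deterministic one, where
$\omega$ is the matrix multiplication exponent.

Two related problems have been more expensive to solve in strongly polynomial
time. The \emph{minimum-norm base}, which the Fujishige--Wolfe algorithm seeks,
gives primal and dual optimal solutions to \eqref{eq:sfm}, and a minimizer of
$f(S)-\lambda|S|$ for every $\lambda$. Fujishige's decomposition algorithm
\cite{Fuj80} finds it with $O(n)$ minimizations. In \emph{line search}, one asks
how far one can move in a given direction inside the submodular polyhedron
\cite{Nagano}. The discrete Newton method needs $O(n^2)$ minimizations for this
\cite{GGJ}; see \cite{GZ} for a recent weakly polynomial algorithm. Combined
with \cite{EN}, these reductions give $\widetilde O(n^3\cdot\EO+n^4)$ and
$\widetilde O(n^4\cdot\EO+n^5)$, respectively. These are the best strongly
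polynomial bounds that we know of.

\paragraph{Our contributions}
We solve \eqref{eq:sfm}, the minimum-norm base problem, and line search
deterministically in time
\[
O(n^2\log n\cdot\EO+n^3\log n)
\]
(Theorems~\ref{thm:main} and~\ref{thm:line}). The algorithms use only rational
operations and comparisons, and on rational input all numbers have polynomial
encoding length. For \eqref{eq:sfm} itself, we do not reduce the number of
evaluations below that of \cite{EN,Jiang}; the gain is in the remaining time and
in determinism. For the other two problems, both terms improve by factors of at
least $n$ and $n^2$, respectively. Our constants are large and have not been
optimized.

\medskip\noindent
\emph{Rank-one rescaling.} Vaidya's cutting plane method \cite{Vaidya} makes
$O(n\log(n/\varepsilon))$ oracle calls and spends $O(n^\omega)$ time on each.
Following \cite{LSW}, Jiang, Lee, Song, and Wong \cite{JLSW} reduced this to
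$O(n^2)$ amortized time, using random projections and fast rectangular matrix
multiplication to estimate leverage scores. We obtain their bound with neither
tool (Theorem~\ref{thm:cp}). From Vaidya we take the log-determinant, the
leverage scores, and the rule for dropping constraints. As in geometric
rescaling algorithms, however, our matrix changes only at explicit steps, and
not whenever the query point moves. Each step has rank one and is paid for by a
potential function, so we can maintain all leverage scores exactly.

\medskip\noindent
\emph{Separated query points.} Suppose that the coordinates of a query point are
$1/\mathrm{poly}(n)$ apart. We show that the greedy cut then separates this
point from a whole cube of side $1/\mathrm{poly}(n)$ around the optimum. Such a
query point is always available, unless two coordinates of the optimum are
provably equal, in which case we merge them. Hence a single run of the cutting
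plane method, at inverse polynomial accuracy, solves the problem exactly. The
idea of using a single run is due to \cite{EN}, and deducing exact equations
from thin directions goes back to \cite{GLS,Jiang}. Our argument allows a
fractional optimum, and it allows the function to change between calls, as in
the sliding technique of \cite{DVZ}. This is what yields the minimum-norm base
and line search.

\medskip\noindent
\emph{Short certificates.} The standard dual certificate for \eqref{eq:sfm} is a
convex combination of $n$ extreme bases, and checking it takes $\Theta(n^2)$
evaluations. Chakrabarty, Lee, Sidford, and Wong \cite{CLSW} pointed out that no
shorter proof of optimality was known. We show that $O(n\log n)$ evaluations
suffice if the bases are suitably chosen (Theorem~\ref{thm:cert}).

\medskip
Section~\ref{sec:prelim} collects the background. Section~\ref{sec:cp} presents
the cutting plane method, and Section~\ref{sec:strong} the strongly polynomial
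algorithms. Section~\ref{sec:cert} treats certificates. Two technical lemmas are
proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

The facts in this section can be found in \cite{FujBook}. For $z\in\R^V$ and
$S\subseteq V$, we write $z(S)=\sum_{v\in S}z(v)$, and $\chi_S$ is the indicator
vector of $S$. For a positive definite matrix $R$, let
$\|z\|_R=\sqrt{z^\T Rz}$.

\paragraph{Bases and tight sets}
The \emph{base polytope} $B(f)$ consists of the vectors $y\in\R^V$ with
$y(V)=f(V)$ and $y(S)\le f(S)$ for all $S$. An ordering $v_1,\dots,v_n$ of $V$,
with \emph{prefixes} $S_j=\{v_1,\dots,v_j\}$, defines the \emph{extreme base}
$y(v_j)=f(S_j)-f(S_{j-1})$. The extreme bases are the vertices of $B(f)$.

A set $S$ is \emph{tight} for $y\in B(f)$ if $y(S)=f(S)$. Tight sets are closed
under union and intersection. A chain
$\emptyset=A_0\subseteq\dots\subseteq A_s=V$ defines the \emph{minors}
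$S\mapsto f(A_{i-1}\cup S)-f(A_{i-1})$ on the blocks $A_i\setminus A_{i-1}$. The
face of $B(f)$ on which all $A_i$ are tight is the Cartesian product of the base
polytopes of these minors.

\paragraph{The Lov\'asz extension}
For $z\in[0,1]^V$, let
\[
\hat f(z)=\int_0^1 f(\{v:z(v)>s\})\,ds .
\]
For $y\in B(f)$ we have $\hat f(z)\ge y^\T z$. Equality holds exactly when all
the sets $\{v:z(v)>s\}$, $0\le s<1$, are tight for $y$.

\paragraph{The minimum-norm base}
Edmonds \cite{Edmonds} proved that
\begin{equation}\label{eq:edmonds}
\min_{S\subseteq V}f(S)=\max_{y\in B(f)}\ \sum_{v\in V}\min\{y(v),0\}.
\end{equation}

\begin{theorem}[Fujishige \cite{Fuj80}]\label{thm:fuj}
Let $y^*$ be the point of $B(f)$ with the least Euclidean norm. For every
$\lambda\in\R$, the sets $\{v:y^*(v)<\lambda\}$ and $\{v:y^*(v)\le\lambda\}$ are
tight for $y^*$. In particular, $\{v:y^*(v)<0\}$ and $y^*$ are optimal for the
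two sides of \eqref{eq:edmonds}.
\end{theorem}

\section{Cutting plane method via rank-one rescaling}\label{sec:cp}

This section does not use submodularity. We fix a convex set
$C\subseteq[-2,2]^n$; any other bounding box reduces to this one by scaling.

\paragraph{Systems and their centers}
A \emph{system} consists of affine functions $t_i(z)=a_i^\T z+b_i$ and
multipliers $\mu_i>0$, for $i$ in a finite set $I$, and a number $\nu$. We
require $R=\sum_i a_ia_i^\T$ to be positive definite. The system is \emph{valid}
if
\[
t_i(z)\ge0\quad(i\in I)\qquad\text{and}\qquad \sum_i\mu_it_i(z)\le\nu
\qquad\text{for all }z\in C.
\]
The \emph{initial system} has $t_i(z)=z(i)+2$ and $\mu_i=1$ for $i=1,\dots,n$,
and $\nu=4n$. It is valid. Define
\[
Q=R^{-1},\qquad P_{ij}=a_i^\T Qa_j,\qquad \tau_i=P_{ii},\qquad
r_i=\tau_i/\mu_i .
\]
The $\tau_i$ are the leverage scores. Since $P$ is an orthogonal projection of
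rank $n$,
\begin{equation}\label{eq:proj}
0\le\tau_i\le1,\qquad \sum_i\tau_i=n,\qquad \sum_jP_{ij}^2=\tau_i .
\end{equation}
The \emph{center} of the system is $x=Q\sum_i(r_i^2-b_i)a_i$. Equivalently,
\begin{equation}\label{eq:center}
\sum_i\bigl(t_i(x)-r_i^2\bigr)a_i=0 .
\end{equation}
We write $E=\{w:\|w-x\|_R\le1\}$ for the unit ellipsoid around the center.

\subsection{The rescaling algorithm}

Set $\gamma=10^{-8}$, $\theta=10^{-11}$, and $c=31/32$. A system is
\emph{balanced} if $\tau_i\ge\theta$ and $r_i\le5$ for all $i$. We modify
systems by three kinds of steps.

\begin{description}
\item[\normalfont\textsc{Rescale}] is allowed if $\max_jr_j>5$. Choose $i$
attaining the maximum, and replace $t_i$ by $ct_i$ and $\mu_i$ by $\mu_i/c$.

\item[\normalfont\textsc{Drop}] is allowed if $\max_jr_j\le5$ and
$\tau_i<\theta$ for some $i$. Remove one such $i$ from $I$.

\item[\normalfont\textsc{Cut}$(t)$] is allowed if the system is balanced, and
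$t(z)=a^\T z+b$ is nonconstant, nonnegative on $C$, and nonpositive at some
point of $E$. Multiply $t$ by a positive number so that $\sigma=a^\T Qa$ lies in
$[\gamma/4,\gamma]$, and let $q_i=a_i^\T Qa$. Set
\[
\mu_i:=\mu_i-4\sigma q_i\quad(i\in I),\qquad
\nu:=\nu+4\sigma\Bigl(b-\sum_iq_ib_i\Bigr),
\]
and add $t$ to the system with multiplier $4\sigma$.
\end{description}

The subroutine \textsc{Balance} applies \textsc{Rescale} or \textsc{Drop} for as
long as one of them is allowed. When it stops, the system is balanced. Given
$0<\varepsilon\le1$, let $L=\ln\bigl(40n/(\theta\varepsilon)\bigr)$, and note
that $L\ge10$.

\begin{algorithm}[ht]
\caption{Rescale-and-Cut}\label{alg:cp}
\begin{algorithmic}[1]
\State Start with the initial system.
\Loop
\State Call \textsc{Balance}, and query the separation oracle at the center $x$.
\State If $x\in C$, return $x$.
\State Otherwise we get $a\ne0$ with $t(z)=a^\T(z-x)\ge0$ on $C$. Apply
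\textsc{Cut}$(t)$.
\EndLoop
\Statex As soon as the total number of steps exceeds $500nL/\theta$, stop and
report that $C$ contains no ball of radius $\varepsilon$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:cp}
Algorithm~\ref{alg:cp} finds a point of $C$ or correctly reports that $C$
contains no ball of radius $\varepsilon$. It is deterministic, makes
$O(n\log(n/\varepsilon))$ oracle calls, and uses $O(n^3\log(n/\varepsilon))$
arithmetic operations, including one square root per call.
\end{theorem}

\subsection{Analysis}

We measure progress by the potential
\[
\Psi=\ln\det R-\nu-\sum_i\frac{\tau_i^2}{\mu_i},
\]
and call $\tau_i^2/\mu_i$ the \emph{penalty} of $i$. Initially $\Psi=-5n$. The
center is defined so that, in a cut, the first-order changes of $\nu$ and of the
penalties cancel. In a rescaling, leverage moves from the index with the largest
ratio $r_i$ to indices where it is penalized no more heavily.

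\begin{lemma}\label{lem:steps}
Along any sequence of allowed steps from the initial system, the system remains
valid, and $\mu_i\ge\theta/10$ for all $i$. Moreover:
\begin{enumerate}[(i)]
\item \textsc{Cut} increases $\Psi$ by at least $125\theta$;
\item \textsc{Drop} decreases $\Psi$ by at most $22\theta$;
\item \textsc{Rescale} increases $\Psi$ by at least $\theta/200$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of steps.

\emph{Cut.} We have $\sum_iq_ia_i=a$ and $\sum_iq_i^2=\sigma$, and
$q_i^2\le\sigma\tau_i$ by Cauchy--Schwarz. Thus $t-\sum_iq_it_i$ is the constant
$\delta=b-\sum_iq_ib_i$. Both $\sum_i\mu_it_i$ and $\nu$ change by
$4\sigma\delta$, so the validity inequalities are preserved.

The old multipliers are multiplied by $1-u_i$, where $u_i=4\sigma q_i/\mu_i$.
Since the system was balanced, $\mu_i\ge\tau_i/5\ge\theta/5$, and so
$|u_i|\le20\gamma^{3/2}/\sqrt\theta\le1/2$. Hence they remain at least
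$\theta/10$. The new multiplier is $4\sigma\ge\gamma$.

The term $\ln\det R$ grows by $\ln(1+\sigma)$. The new index has leverage score
$\sigma/(1+\sigma)$, so its penalty is at most $\sigma/4$. The old leverage
scores do not increase. Since $1/(1-u)\le1+u+2u^2$ for $|u|\le1/2$, the old
penalties grow in total by at most
\[
\sum_i\frac{\tau_i^2}{\mu_i}(u_i+2u_i^2)
=4\sigma\sum_iq_ir_i^2+32\sigma^2\sum_i\frac{r_i^3q_i^2}{\tau_i}
\le4\sigma\sum_iq_ir_i^2+\frac{4000\sigma^3}{\theta}.
\]
Multiplying \eqref{eq:center} by $a^\T Q$ gives
$\sum_iq_it_i(x)=\sum_iq_ir_i^2$, so $\delta=t(x)-\sum_iq_ir_i^2$. Also
$t(x)\le\sqrt\sigma$, because $t$ is nonpositive somewhere in $E$. Therefore
$\Psi$ grows by at least
\[
\ln(1+\sigma)-\frac\sigma4-4\sigma t(x)-\frac{4000\sigma^3}{\theta}
\ \ge\ \sigma\Bigl(\frac34-\frac\gamma2-4\sqrt\gamma
-\frac{4000\gamma^2}{\theta}\Bigr)\ \ge\ \frac\sigma2\ \ge\ 125\theta .
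\]

\emph{Drop and Rescale.} Both preserve the validity inequalities, leave $\nu$
unchanged, and decrease no remaining multiplier. Both replace $R$ by
$R-\eta a_ia_i^\T$, with $\eta=1$ and $\eta=1-c^2$, respectively. In each case
$\eta\tau_i<1$, so the matrix remains positive definite. Put
\[
r=\max_jr_j,\qquad \beta=\frac{\eta}{1-\eta\tau_i},\qquad
D=\beta\tau_i(1-\tau_i).
\]
The term $\ln\det R$ decreases by $-\ln(1-\eta\tau_i)\le\beta\tau_i$. By the
Sherman--Morrison formula, the new leverage score of $j\ne i$ is
$\tau_j'=\tau_j+\beta P_{ij}^2$. By \eqref{eq:proj}, these increases sum to $D$,
and $\tau_j'\le(1+\beta)\tau_j$. Hence the penalties of the indices $j\ne i$
grow by
\begin{equation}\label{eq:others}
\sum_{j\ne i}(\tau_j'-\tau_j)\frac{\tau_j'+\tau_j}{\mu_j}\le(2+\beta)rD .
\end{equation}

For \textsc{Drop}, we have $\beta\le2$, $r\le5$, and $D=\tau_i<\theta$. The loss
is at most $2\theta+20\theta$.

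For \textsc{Rescale}, we have $r=r_i$ and $\beta\le(1-c^2)/c^2<1/15$. Since the
leverage scores still sum to $n$, the new score of $i$ is $\tau_i-D$. As
$D\le\beta\tau_i$, the penalty of $i$ changes by
\[
\frac{c(\tau_i-D)^2-\tau_i^2}{\mu_i}
=-(1-c)r\tau_i-\frac{cD(2\tau_i-D)}{\mu_i}
\le-(1-c)r\tau_i-c(2-\beta)rD .
\]
Adding \eqref{eq:others}, the total penalty changes by at most
\[
r\tau_i\Bigl(\beta\bigl(2(1-c)+2\beta\bigr)-(1-c)\Bigr)\le-\frac{r\tau_i}{64}.
\]
So $\Psi$ grows by at least $\tau_i(5/64-1/15)\ge\tau_i/100$. Finally,
$\tau_i>5\mu_i\ge\theta/2$.
\end{proof}

\begin{lemma}\label{lem:bounds}
Suppose that $C$ contains a ball of radius $\varepsilon$. Then any sequence of
allowed steps from the initial system has length at most $500nL/\theta$. Every
balanced system in the sequence satisfies $\|z-x\|_R\le50nL/\theta$ for all
$z\in C$.
\end{lemma}

\begin{proof}
Let $z_0$ be the center of the ball. Validity gives
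$t_i(z_0)\ge\varepsilon\|a_i\|_2$, and hence
$0<\sum_i\|a_i\|_2\le10\nu/(\theta\varepsilon)$. Every eigenvalue of $R$ is at
most $(\sum_i\|a_i\|_2)^2$, so
\[
\Psi\le2n\ln\frac{10\nu}{\theta\varepsilon}-\nu
=2nL+2n\ln\frac{\nu}{4n}-\nu\le2nL-\frac\nu2 .
\]
Since $|I|\ge n$ at all times, there are never more drops than cuts. By
Lemma~\ref{lem:steps}, after $k$ steps we have $\Psi\ge-5n+k\theta/200$. Thus
$k\theta/200+\nu/2\le2nL+5n\le5nL/2$. This bounds $k$, and it shows that
$\nu\le5nL$.

Now let the system be balanced, so that $\mu_i\ge\theta/5$ and $|I|\le n/\theta$.
Let $z\in C$. The vector $(t_i(z)-t_i(x))_i$ has norm $\|z-x\|_R$, and by
\eqref{eq:center} it is orthogonal to $(t_i(x)-r_i^2)_i$. Therefore
\[
\|z-x\|_R\le\bigl\|(t_i(z)-r_i^2)_i\bigr\|_2\le\sum_it_i(z)+25|I|
\le\frac{5\nu+25n}{\theta}\le\frac{50nL}{\theta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
Apart from choosing the scaling factor in \textsc{Cut}, each step and each
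computation of the center takes $O(n^2)$ rational operations. If a step changes
$R$ to $R'$, then $R\preceq R'\preceq2R$ for \textsc{Cut}, and
$R/2\preceq R'\preceq R$ otherwise.
\end{lemma}

\begin{proof}
Indices are added only to balanced systems, so $|I|\le n/\theta+1=O(n)$. We
store $Q$ and all the $\tau_i$. A step changes $Q$ by a rank-one matrix, which
the Sherman--Morrison formula gives in $O(n^2)$ time. Each $\tau_i$ is then
updated with one inner product. The $q_i$ and the center take a constant number
of matrix-vector products. The inequalities follow from
$aa^\T\preceq(a^\T Qa)R$, which holds for every vector $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Every cut is allowed, since $t(x)=0$, and one square root suffices to scale it.
The theorem follows from Lemmas~\ref{lem:bounds} and~\ref{lem:cost}.
\end{proof}

\section{Strongly polynomial algorithms}\label{sec:strong}

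We treat our three problems through a common oracle. Let $N$ be the least power
of two with $N\ge2n+2$. Let $\bar V=V\cup\{\top,\bot\}$, and extend every
$z\in\R^V$ by $z(\top)=1$ and $z(\bot)=0$. We assume that there is an unknown
\emph{target} $z^*\in[0,1]^V$ with
\begin{equation}\label{eq:target}
z^*(u)=z^*(v)\quad\text{or}\quad|z^*(u)-z^*(v)|\ge1/N
\qquad\text{for all }u,v\in\bar V,
\end{equation}
and that the following oracle is available.

\begin{center}
\fbox{\begin{minipage}{0.82\textwidth}
\textsf{Oracle} \textsc{Chain}\\
\textbf{Input:} Sets $S_0\subset S_1\subset\dots\subset S_k\subseteq V$.\\
\textbf{Output:} The values $h(S_0),\dots,h(S_k)$ of a submodular function $h$
such that
\[
\hat h(z^*)\le\min_jh(S_j).
\]
The function $h$ may differ from call to call.
\end{minipage}}
\end{center}

A call is \emph{final} if the inequality holds with equality. Our goal is to
make a call that we know to be final. For example, take $h=f$ and
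$z^*=\chi_{S^*}$ for a minimizer $S^*$. Then the chain of a final call contains
a minimizer of $f$.

\subsection{Separated points and greedy cuts}

We maintain a partition of $\bar V$ into classes $K_u$, indexed by a set $U$ of
representatives, with $u\in K_u$ and $\top,\bot\in U$. The partition is
\emph{correct} if $z^*$ is constant on every class. For each pair $p=\{u,v\}$ in
$U$, fix an order and put $\ell_p(z)=z(u)-z(v)$. This is an affine function on
$\R^V$, and its gradient $e_p$ has at most two nonzero entries. A point $w$ is
\emph{$\delta$-separated} if $|\ell_p(w)|\ge\delta$ for all pairs $p$ in $U$.

The next lemma is the only place where the scheme uses submodularity. The size
of the cube in it does not depend on the function values.

\begin{lemma}\label{lem:margin}
Suppose that the partition is correct and $w$ is $2\varepsilon$-separated. With
at most one oracle call and $O(n^2)$ operations, we can either recognize this
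call as final, or find $t(z)=a^\T z+b$ with $\|a\|_1=1$ such that $t(w)\le0$ and
$t\ge0$ on $z^*+[-\varepsilon,\varepsilon]^V$.
\end{lemma}

\begin{proof}
If $w(u)<0$ for some $u\in U$, then $w(u)\le-2\varepsilon$, and we take
$t(z)=z(u)+\varepsilon$. Likewise, if $w(u)>1$, we take
$t(z)=1+\varepsilon-z(u)$.

Otherwise, list $U$ as $\top=u_0,u_1,\dots,u_{k+1}=\bot$ in decreasing order of
$w$. Call the oracle on the sets $S_j=(K_{u_0}\cup\dots\cup K_{u_j})\cap V$ for
$0\le j\le k$. Let $m=\min_jh(S_j)$ and $h_j=h(S_j)-m\ge0$. Define $g\in\R^V$ by
$g(u_j)=h_j-h_{j-1}$ for $1\le j\le k$, and zero elsewhere. Put
$\varphi(z)=h_0+g^\T z$.

For $0\le s<1$, the set $X=\{v\in V:z^*(v)>s\}$ is the union of $S_0$ and some
of the classes $K_{u_1},\dots,K_{u_k}$. By submodularity,
\[
h(X)-h(S_0)=\sum_{j:\,u_j\in X}\bigl(h(X\cap S_j)-h(X\cap S_{j-1})\bigr)
\ge g(X).
\]
Integrating over $s$ gives
\begin{equation}\label{eq:phi}
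\varphi(z^*)\le\hat h(z^*)-m\le0 .
\end{equation}
If $g=0$, then $\varphi(z^*)=h_0\ge0$, and \eqref{eq:phi} shows that the call is
final. If $g\ne0$, then summation by parts gives
\[
\varphi(w)=\sum_{j=0}^kh_j\bigl(w(u_j)-w(u_{j+1})\bigr)
\ge2\varepsilon\sum_{j=0}^kh_j\ge\varepsilon\|g\|_1 .
\]
By \eqref{eq:phi}, we have $\varphi\le\varepsilon\|g\|_1$ on
$z^*+[-\varepsilon,\varepsilon]^V$. So we take $t=\varepsilon-\varphi/\|g\|_1$.
\end{proof}

A separated point could be found by random perturbation. The following two
lemmas find one deterministically. They are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:select}
Let $w_0,w_1\in\R^V$, and let $F$ be a set of pairs with weights $\pi_p>0$. In
$O(|F|+n)$ operations, we can find a point $w=(1-s)w_0+sw_1$ and numbers
$\kappa_p\ge1$ such that
\[
\sum_{p\in F}\kappa_p\pi_p\le8\sum_{p\in F}\pi_p,\qquad
|\ell_p(w)|\ge\kappa_p^{-4}\max\{|\ell_p(w_0)|,|\ell_p(w_1)|\}\quad(p\in F).
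\]
Here $s\in[0,1]$ is a rational of encoding length $O(\log n)$.
\end{lemma}

\begin{lemma}\label{lem:spread}
Let $\alpha>0$. Suppose that for every pair $p$ in $U$ we can compute, in $O(n)$
operations, a point $w^p$ with $|\ell_p(w^p)|\ge\alpha$. Then in $O(n^2\log n)$
operations we can find an $\alpha N^{-40}$-separated convex combination of these
points. Its coefficients have encoding length polynomial in $n$.
\end{lemma}

\subsection{The strongly polynomial scheme}

Set
\[
\Gamma=10^{15}N^2,\qquad \alpha=\frac1{2N\Gamma},\qquad
\varepsilon=\frac{\alpha^2}{4N^{52}} .
\]
We apply the steps of Section~\ref{sec:cp} to the unknown cube
$C=z^*+[-\varepsilon,\varepsilon]^V$. For this $\varepsilon$ we have
$L\le59\ln N+101\le200N$, and hence
\begin{equation}\label{eq:Gamma}
L=O(\log n)\qquad\text{and}\qquad 50nL/\theta\le\Gamma .
\end{equation}
In Algorithm~\ref{alg:main}, merging two classes does not change the system,
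which stays in $\R^V$ throughout. When a class is merged with that of $\top$ or
$\bot$, the latter remains the representative.

\begin{algorithm}[ht]
\caption{Merge-and-Cut}\label{alg:main}
\begin{algorithmic}[1]
\State Start with the initial system and the partition of $\bar V$ into
singletons.
\For{$i=0,1,2,\dots$}
\State Call \textsc{Balance}, and compute the center $x$.
\State While some pair $p$ in $U$ has $|\ell_p(x)|<\frac1{2N}$ and
$e_p^\T Qe_p<\alpha^2$, merge its classes.\label{l:merge}
\State If $\log_2N$ divides $i$, compute an $\alpha N^{-40}$-separated point
$\bar w\in E$.\label{l:spread}
\State Find a $2\varepsilon$-separated point $w$ between $x$ and
$x'=x+\alpha(\bar w-x)$.\label{l:select}
\State Apply Lemma~\ref{lem:margin} to $w$. If it recognizes a final call, stop.
\State Otherwise apply \textsc{Cut}$(t)$, scaling $t$ by a power of two.
\EndFor
\end{algorithmic}
\end{algorithm}

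\begin{theorem}\label{thm:scheme}
Algorithm~\ref{alg:main} stops with a final call after $O(n\log n)$ oracle calls
and $O(n^3\log n)$ rational operations and comparisons. If the answers of the
oracle are rational, then all numbers computed have encoding length polynomial
in $n$ and in the largest encoding length of an answer.
\end{theorem}

\begin{proof}
\emph{Correctness.} We show by induction that the partition stays correct, that
every line can be carried out, and that every cut is allowed. Assume this for
the earlier iterations. By Lemma~\ref{lem:bounds} and \eqref{eq:Gamma},
\textsc{Balance} stops, and then
\begin{equation}\label{eq:radius}
\|z^*-x\|_R\le\Gamma .
\end{equation}
A pair merged in line~\ref{l:merge} satisfies
$|\ell_p(z^*)|\le|\ell_p(x)|+\Gamma\|e_p\|_Q<1/N$. By \eqref{eq:target},
$\ell_p(z^*)=0$. So the partition stays correct, and $\top$ and $\bot$ are never
merged with each other.

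Every remaining pair $p$ has a point $w^p\in E$ with $|\ell_p(w^p)|\ge\alpha$.
If $|\ell_p(x)|\ge1/(2N)$, take $w^p=x$. Otherwise $e_p^\T Qe_p\ge\alpha^2$, and
one of the two points
\[
x\pm\frac{\alpha\,Qe_p}{e_p^\T Qe_p}
\]
will do. Since $e_p$ has at most two nonzero entries, this takes $O(n)$
operations. Thus Lemma~\ref{lem:spread} implements line~\ref{l:spread}.

Consider line~\ref{l:select}. The point $\bar w$ is still
$\alpha N^{-40}$-separated, since $U$ only shrinks. When it was computed, it
satisfied $\|\bar w-z^*\|_R\le\Gamma+1$. Fewer than $\log_2N$ cuts have been
made since then. By Lemma~\ref{lem:cost} and \eqref{eq:radius}, the current
matrix and center satisfy
\[
\|\bar w-x\|_R\le\sqrt N(\Gamma+1)+\Gamma\le2N\Gamma=1/\alpha .
\]
Hence $x'\in E$. For every pair $p$ we have
$\alpha\ell_p(\bar w)=\ell_p(x')-(1-\alpha)\ell_p(x)$, and so
\[
\max\{|\ell_p(x)|,|\ell_p(x')|\}\ge\alpha^2N^{-40}/2 .
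\]
Apply Lemma~\ref{lem:select} to $x$ and $x'$, with unit weights on all pairs.
There are at most $N^2/2$ pairs, so $\kappa_p\le4N^2\le N^3$. The resulting
point $w\in E$ has $|\ell_p(w)|\ge\alpha^2N^{-52}/2=2\varepsilon$ for all $p$.
By Lemma~\ref{lem:margin}, we either stop with a final call or make an allowed
cut. This completes the induction.

\emph{Running time.} By Lemma~\ref{lem:bounds} and \eqref{eq:Gamma}, there are
$O(n\log n)$ steps, and hence $O(n\log n)$ iterations. Before scaling, a cut has
$\|a\|_1=1$, so $|\ln(a^\T Qa)|=O(n\log n)$ by Lemma~\ref{lem:cost}. The scaling
factor is therefore found by $O(n\log n)$ doublings or halvings, and every step
costs $O(n^2)$. Line~\ref{l:merge} needs a single pass over the pairs.
Line~\ref{l:spread} costs $O(n^2\log n)$ and is executed $O(n)$ times. All other
work costs $O(n^2)$ per iteration.

\emph{Encoding length.} The coefficients of the functions given by
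Lemma~\ref{lem:margin} are computed from $\varepsilon$ and the answers of one
oracle call; the point $w$ only selects a coordinate or an ordering. Each $t_i$
is such a function, or an initial one, multiplied by $2^jc^{j'}$ with
$|j|,j'=O(n\log n)$. Hence $R$, $Q$, $\tau_i$, $q_i$, and $\sigma$ have
polynomial length. Each $\mu_i$, and also $\nu$, results from $O(n\log n)$
updates, each of which divides by $c$ or adds a number of polynomial length. So
these numbers, and with them $x$ and the $w^p$, have polynomial length. By
Lemmas~\ref{lem:select} and~\ref{lem:spread}, the same holds for $\bar w$, $w$,
and the points formed while computing them.
\end{proof}

\paragraph{Comparison to the Ene--Nguyen algorithm}
In \cite{EN}, a cut may point in a direction in which the current body is too
thin for further progress. The algorithm then extracts a nearly cancelling
combination of bases, derives precedence arcs as in \cite{DVZ,IFF,LSW} until a
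cycle can be contracted, and recenters in a subspace. With separated query
points, the body always contains the cube $C$, so this situation does not arise.
We need neither arcs nor recentering.

\subsection{Finding the minimum-norm base}

With $h=f$, Theorem~\ref{thm:scheme} already solves \eqref{eq:sfm}. For the
minimum-norm base, we split the ground set along tight sets, as in Fujishige's
decomposition algorithm \cite{Fuj80}. A fractional target lets us split at the
median in a single run.

\begin{theorem}\label{thm:main}
There is a deterministic strongly polynomial algorithm that computes the
minimum-norm base of $f$ in time $O(n^2\log n\cdot\EO+n^3\log n)$. In
particular, it finds optimal solutions to \eqref{eq:sfm} and to its dual in
\eqref{eq:edmonds} within this time.
\end{theorem}

\begin{proof}
\emph{The target.} Let $y^*$ be the minimum-norm base, and let $\lambda^*$ be
its $\lceil n/2\rceil$th smallest entry. The sets $S^-=\{v:y^*(v)<\lambda^*\}$
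and $S^+=\{v:y^*(v)\le\lambda^*\}$ satisfy $|S^-|<n/2\le|S^+|$. Let
$Z=\{z\in[0,1]^V:z(V)=n/2\}$, and let
\[
z^*=\chi_{S^-}+\frac{n/2-|S^-|}{|S^+\setminus S^-|}\,\chi_{S^+\setminus S^-}
\ \in Z .
\]
The entries of $z^*$ have a common denominator of at most $2n$, so
\eqref{eq:target} holds. For $z\in Z$ we have
\[
(y^*)^\T(z-z^*)=\sum_v\bigl(y^*(v)-\lambda^*\bigr)\bigl(z(v)-z^*(v)\bigr),
\]
and every term of this sum is nonnegative. Since $S^-$ and $S^+$ are tight by
Theorem~\ref{thm:fuj},
\begin{equation}\label{eq:slice}
\hat f(z)\ge(y^*)^\T z\ge(y^*)^\T z^*=\hat f(z^*)\qquad(z\in Z).
\end{equation}

\emph{The oracle.} Given a chain, add $\emptyset$ and $V$ to it. Compute the
lower convex hull of the points $(|S|,f(S))$ for $S$ in the chain. Take an edge
of the hull above $n/2$. Let $\lambda$ be its slope, and let $A'\subset B'$ be
the sets at its ends. Let $z'$ be the point of $Z$ on the segment from
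$\chi_{A'}$ to $\chi_{B'}$.

We answer with $h(S)=f(S)-\lambda|S|$. Both $A'$ and $B'$ minimize $h$ on the
extended chain, and $\hat h-\hat f$ is constant on $Z$. So \eqref{eq:slice}
gives
\[
\hat h(z^*)\le\hat h(z')=h(A')\le\min_jh(S_j),
\]
as required. A call costs $O(n\cdot\EO+n^2)$, and for rational $f$ its answers
have polynomial length.

\emph{The recursion.} Run Algorithm~\ref{alg:main}. At the final call we have
$\hat h(z')=\hat h(z^*)$, so both inequalities in \eqref{eq:slice} are
equalities for $z'$. By the first, $A=\{v:z'(v)=1\}$ and $B=\{v:z'(v)>0\}$ are
tight for $y^*$. By the second, $y^*(v)=\lambda^*$ whenever $0<z'(v)<1$. Hence
\[
y^*(v)=\frac{f(B)-f(A)}{|B\setminus A|}\qquad(v\in B\setminus A).
\]
The face on which $A$ and $B$ are tight is a product of base polytopes. So the
restrictions of $y^*$ to $A$ and to $V\setminus B$ are the minimum-norm bases of
the corresponding minors. We compute them recursively; ground sets of size at
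most one are trivial.

Since $z'(V)=n/2$, both $A$ and $V\setminus B$ have at most $n/2$ elements. The
costs of the levels of the recursion therefore decrease geometrically. In total
we use $O(n^2\log n)$ evaluations and $O(n^3\log n)$ further operations. This
includes $O(n)$ time per evaluation to write down the set.
\end{proof}

\subsection{Line search}

Let $y_0\in\R^V$ satisfy $y_0(S)\le f(S)$ for all $S$, and let $d\in\R^V$ have
at least one positive entry. The line search problem asks for
\[
\lambda^*=\max\{\lambda:y_0(S)+\lambda d(S)\le f(S)\text{ for all }
S\subseteq V\}.
\]

\begin{theorem}\label{thm:line}
There is a deterministic strongly polynomial algorithm that computes $\lambda^*$
in time $O(n^2\log n\cdot\EO+n^3\log n)$.
\end{theorem}

\begin{proof}
Replacing $f$ by $f-y_0$, we may assume $y_0=0$ and $f\ge0$. Then
$\lambda^*=\min\{f(S)/d(S):d(S)>0\}\ge0$. Let $S^*$ attain this minimum, and let
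$z^*=\chi_{S^*}$.

We keep the least ratio $\lambda$ seen so far, starting from a singleton $\{v\}$
with $d(v)>0$. Given a chain, the oracle first updates $\lambda$ using the sets
$S_j$ with $d(S_j)>0$. It then answers with $h=f-\lambda d$. Since
$\lambda\ge\lambda^*\ge0$ and $f\ge0$, we have $h(S^*)\le0\le\min_jh(S_j)$. So
Theorem~\ref{thm:scheme} applies. At a final call $h(S^*)=0$, which means
$\lambda=\lambda^*$. As $\lambda$ is always of the form $f(S)/d(S)$, the answers
have polynomial length on rational input.
\end{proof}

\section{Short dual certificates}\label{sec:cert}

By \eqref{eq:edmonds}, the optimality of a set can be proved by exhibiting a
base $y$, written as a convex combination of extreme bases. To check the proof,
one evaluates $f$ on the set itself and on the prefixes of the orderings used.
We show that the orderings can be made to share most of their prefixes. This is
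an existence result: we do not claim to find them within the time bound of
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:cert}
Every $y\in B(f)$ is a convex combination of at most $n$ extreme bases whose
orderings together have at most $2d(1+\lceil\log_2d\rceil)$ distinct prefixes
other than $\emptyset$ and $V$, where $d=n-1$. Hence the minimum of $f$ has a
certificate that can be checked with $O(n\log n)$ evaluations.
\end{theorem}

For $x\in B(f)$, let $W_x$ be the linear space parallel to the smallest face of
$B(f)$ that contains $x$. The next lemma is a variant of the two-point case of a
theorem of Dobbins \cite{Dobbins} on barycenters of points in low-dimensional
faces.

\begin{lemma}\label{lem:midpoint}
Every $y\in B(f)$ is the midpoint of two bases $x$ and $\bar x$ such that
$\dim W_x+\dim W_{\bar x}\le d$ and both dimensions are at most
$\lceil d/2\rceil$.
\end{lemma}

\begin{proof}
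The polytope $K=B(f)\cap(2y-B(f))$ is nonempty, and it is symmetric under the
map $x\mapsto\bar x=2y-x$. The smallest face of $K$ containing $x$ is parallel
to $W_x\cap W_{\bar x}$. Both spaces lie in the $d$-dimensional space
$\{z:z(V)=0\}$. Hence $\dim W_x+\dim W_{\bar x}$ is at most $d$ at the vertices
of $K$, and at most $d+1$ on its edges.

Call a vertex $x$ \emph{high} if $\dim W_x>(d+1)/2$, and \emph{low} if $\bar x$
is high. No vertex is both. Suppose that a high vertex $x$ and a low vertex $z$
are adjacent, and let $m$ be their midpoint. Then $W_m\supseteq W_x$ and
$W_{\bar m}\supseteq W_{\bar z}$, so $\dim W_m+\dim W_{\bar m}>d+1$, a
contradiction.

If every vertex were high or low, then both kinds would occur by symmetry, and
the graph of $K$ would be disconnected. So some vertex is neither high nor low,
and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
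By Carath\'eodory's theorem, it suffices to bound the number of prefixes. We use
induction on $d$. A ground set with one element needs no proper nonempty prefix,
and one with two elements needs at most two. Let $d\ge2$, and take $x$ and
$\bar x$ from Lemma~\ref{lem:midpoint}.

Let $\emptyset=A_0\subset\dots\subset A_s=V$ be a maximal chain of tight sets
for $x$. Every tight set $S$ is a union of blocks $A_i\setminus A_{i-1}$, since
otherwise some $A_{i-1}\cup(S\cap A_i)$ would extend the chain. Therefore
\[
\dim W_x=n-s=\sum_id_i,\qquad\text{where }d_i=|A_i\setminus A_{i-1}|-1 .
\]
On each block, $x$ is a base of the corresponding minor, and
$d_i\le\lceil d/2\rceil<d$. Apply the induction hypothesis to each block.
Concatenating the orderings and multiplying the coefficients expresses $x$ as a
convex combination of extreme bases of $f$. Every prefix used is some $A_i$, or
the union of some $A_{i-1}$ with a prefix used in block $i$.

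Do the same for $\bar x$. The two chains contribute at most $2d$ proper nonempty
sets. The numbers $d_i$ of both chains sum to at most $d$, and each $d_i\ge1$
satisfies $1+\lceil\log_2d_i\rceil\le\lceil\log_2d\rceil$. So the blocks
contribute at most $2d\lceil\log_2d\rceil$ further sets.
\end{proof}

Thus the size of certificates is no obstacle to solving \eqref{eq:sfm} with
$o(n^2)$ evaluations. Whether this is possible remains open.

\appendix
\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Let $\psi_p(s)=\ell_p((1-s)w_0+sw_1)$ and $M_p=\max\{|\psi_p(0)|,|\psi_p(1)|\}$.
Let $\rho_p$ be a root of $\psi_p$ in $[0,1]$ if there is one. Otherwise let it
be an endpoint of $[0,1]$ that minimizes $|\psi_p|$. Then
\begin{equation}\label{eq:root}
|\psi_p(s)|\ge M_p\,|s-\rho_p|\qquad(0\le s\le1).
\end{equation}
Indeed, in the first case the slope of $\psi_p$ is at least $M_p$ in absolute
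value. In the second case $|\psi_p|$ is affine and positive on $[0,1]$, and it
equals $M_p$ at the other endpoint.

We construct nested intervals $[0,1]=J_0\supset J_1\supset\cdots$, counting the
points $\rho_p$ with multiplicity. If $J_j$ contains none of the points, stop
and let $s$ be its midpoint. Otherwise partition $J_j$ into nine disjoint
intervals of equal length. At most three of them contain more than a quarter of
the points in $J_j$, and at most three contain more than a quarter of their
weight. So one of the seven inner intervals does neither; let it be $J_{j+1}$.

The number of points falls by a factor of at least four in each round. Hence
there are $O(\log n)$ rounds, and the total work is $O(|F|+n)$.

Let $j(p)$ be the last index with $\rho_p\in J_{j(p)}$, and set
$\kappa_p=2^{j(p)+2}$. The point $s$ lies in $J_{j(p)+1}$, at distance at least
$9^{-j(p)-2}$ from both of its ends. Thus
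$|s-\rho_p|\ge9^{-j(p)-2}\ge\kappa_p^{-4}$, and \eqref{eq:root} gives the bound
on $|\ell_p(w)|$. Finally,
\[
\sum_p\kappa_p\pi_p\le\sum_{j\ge0}2^{j+2}\,4^{-j}\sum_p\pi_p=8\sum_p\pi_p .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Say that $w$ \emph{spreads} a set $F$ of pairs \emph{at cost} $\Pi$ if we know
weights $\pi_p>0$ with $\sum_{p\in F}\pi_p\le\Pi$ and
$|\ell_p(w)|\ge\alpha\pi_p^{-4}$ for all $p\in F$. In particular,
$|\ell_p(w)|\ge\alpha\Pi^{-4}$ for these pairs. The point $w^p$ spreads $\{p\}$
at cost $1$.

Suppose that $w_0$ and $w_1$ spread disjoint sets $F_0$ and $F_1$ at costs
$\Pi_0$ and $\Pi_1$. Lemma~\ref{lem:select} gives a convex combination that
spreads $F_0\cup F_1$ at cost $8(\Pi_0+\Pi_1)$, with weights $\kappa_p\pi_p$. We
call this a \emph{join}. It takes $O(|F_0|+|F_1|+n)$ operations.

First let $M$ be a matching on $U$. Join the points $w^p$, $p\in M$, along a
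binary tree of depth at most $\log_2N$. In $O(n^2)$ operations, this gives a
point $w_M$ that spreads $M$ at cost $8^{\log_2N}N=N^4$. So
$|\ell_p(w_M)|\ge\alpha N^{-16}$ for all $p\in M$.

Next we refine a partition of $U$ in rounds, starting from the single part $U$.
In each round, pair up the elements of every part, leaving at most one unpaired
per part. Let $M$ be the resulting matching. Sort each part by $w_M$, and split
it at every gap of size at least $\alpha N^{-17}$. Within a new part, the values
of $w_M$ differ by less than $\alpha N^{-16}$, so it contains no pair of $M$.
Thus a part of size $m$ splits into parts of size at most $\lceil m/2\rceil$.
After at most $\log_2N$ rounds, each taking $O(n^2)$ operations, all parts are
singletons.

Every pair in $U$ is split in exactly one round. The point $w_M$ of a round
spreads the pairs split in that round, with weight $N^5$ each. These weights sum
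to at most $N^7$ over all rounds. Join the points of the rounds one after
another. This takes $O(n^2\log n)$ operations, and the result spreads all pairs
at cost $8^{\log_2N}N^7=N^{10}$. It is therefore $\alpha N^{-40}$-separated.
Each nonzero coefficient is a product of $O(\log n)$ numbers of the form $s$ or
$1-s$ from Lemma~\ref{lem:select}.
\end{proof}

\end{document}
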